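\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Full regularity for the planar optimal $p$-compliance problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

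\begin{document}
\maketitle

\begin{abstract}
We describe the minimizers of the planar optimal $p$-compliance problem near every one of their points, for all $p\in(1,+\infty)$. If the force belongs to $L^q$ with $q>2p/(2p-1)$, an optimal set is locally a finite tree whose edges are $C^{1,\alpha}$ up to their ends and meet in threes at $120^\circ$. The tree is finite when the domain is of class $C^{1,\beta}$, and the threshold for $q$ cannot be lowered. For $p\neq2$, regularity was previously known only at $\HH$-a.e.\ point. In place of a monotonicity formula we use a two-point maximum principle, which gives a Liouville theorem for $p$-harmonic functions in simply connected domains.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be open and bounded, let $p\in(1,+\infty)$ and $p'=p/(p-1)$, and let $f\in L^q(\Omega)$ with
\begin{equation}\label{q}
q>q_*:=\frac{2p}{2p-1}.
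\end{equation}
Given a closed proper subset $\Sigma$ of $\overline\Omega$, we write $u_\Sigma$ for the minimizer of
\[
E_p(u)=\frac1p\int_\Omega|\nabla u|^p\,dx-\int_\Omega fu\,dx
\]
in $W^{1,p}_0(\Omega\setminus\Sigma)$. It solves $-\Delta_pu=f$ in $\Omega\setminus\Sigma$ and models a membrane under the load $f$, glued along $\Sigma\cup\partial\Omega$. The $p$-compliance of $\Sigma$ is $C_p(\Sigma)=-E_p(u_\Sigma)$.

\begin{problem}\label{pb}
For a fixed $\lambda>0$, minimize $C_p(\Sigma)+\lambda\HH(\Sigma)$ over the class $\mathcal K(\Omega)$ of closed connected proper subsets of $\overline\Omega$.
\end{problem}

Minimizers exist, and they have positive length if $f\ne0$ and $\lambda$ is small \cite{BL}. To describe their endpoints we need the homogeneous $p$-harmonic function of the slit plane (see \cite{Ar}). Put $\nu_\theta=(\cos\theta,\sin\theta)$, $\tau_\theta=(-\sin\theta,\cos\theta)$ and, for $\rho>0$ and $|\theta|\le\pi/2$,
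\begin{equation}\label{crack}
\z(\rho,\theta)=\rho^{-p}\Bigl(\frac{\cos\theta}{p'}\,\nu_\theta+\frac{\sin\theta}{p}\,\tau_\theta\Bigr),
\qquad U(\z(\rho,\theta))=\rho^{1-p}\cos\theta .
\end{equation}
The function $U$ is homogeneous of degree $1/p'$ and vanishes exactly on $(-\infty,0]\times\{0\}$. A \emph{cracktip of intensity} $m>0$ is the composition of $m^{1/p}U$ with a rigid motion. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{q}, and let $\Sigma$ be a solution of Problem~\ref{pb} with at least two points. Then $\Sigma$ contains no loop, and there is $\alpha\in(0,1)$ such that every $x\in\Sigma\cap\Omega$ has a neighborhood in which $\Sigma$ is one of the following:
\begin{enumerate}[label=(\alph*)]
\item a $C^{1,\alpha}$ arc passing through $x$;
\item three arcs, of class $C^{1,\alpha}$ up to $x$, which meet at $x$ at angles of $120^\circ$;
\item one arc ending at $x$, of class $C^{1,\alpha}$ up to $x$.
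\end{enumerate}
In case (c), $r^{-1/p'}u_\Sigma(x+r\,\cdot)$ converges as $r\to0+$ to a cracktip of intensity $2\lambda/\pi$ or to its opposite.

If $\Omega$ is of class $C^{1,\beta}$ for some $\beta>0$, then (a) also holds at every point of $\Sigma\cap\partial\Omega$, and $\Sigma$ is a finite tree with $C^{1,\alpha}$ edges.
\end{theorem}

The conclusion fails in general for $q<q_*$ (Proposition~\ref{sharp}). We do not treat the borderline case $q=q_*$.

For $p=2$ and $q>2$, Chambolle, Lamboley, Lemenant and Stepanov \cite{CLLS} proved that a minimizer in a $C^1$ domain consists of finitely many curves, with triple points as the only branchings. They left open the $C^{1,\alpha}$ regularity up to the endpoints and the triple points, so Theorem~\ref{main} is new even for $p=2$. For general $p$, Bulanyi and Lemenant \cite{BL} obtained Ahlfors regularity, absence of loops and $C^{1,\alpha}$ regularity at $\HH$-a.e.\ point. For the last two properties they require $q>q_*$ if $p\geq2$, and the stronger condition $q>2p/(3p-3)$ if $p<2$. Bulanyi \cite{B} extended the partial regularity to $\R^N$, $p>N-1$. Both papers conjecture that minimizers are finite unions of $C^{1,\alpha}$ curves. Theorem~\ref{main} settles this in the plane. Our method is two-dimensional and says nothing about $N\ge3$.

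The obstacle identified in \cite{BL,B} is that Bonnet's monotonicity formula \cite{Bo}, on which \cite{CLLS} relies, has no sharp counterpart for $p\neq2$. The recent progress on the Mumford--Shah conjecture \cite{De,OA} and on connected Griffith cracks \cite{LLN} concerns quadratic energies, and we do not use it. We classify blow-up limits by the following result instead.

Let $\G_p$ be the class of continuous functions $u:\R^2\to[0,+\infty)$ such that $D=\{u>0\}$ is neither empty nor $\R^2$, the components of $D$ are simply connected, $u$ is $p$-harmonic in $D$, and
\[
M(u):=\sup_D\PP_u<+\infty,\qquad\text{where }\ \PP_u:=u\,|\nabla u|^{p-1}.
\]
By the interior gradient estimate, the last condition is equivalent to $u\le C\dist(\cdot,D^c)^{1/p'}$.

\begin{theorem}\label{liou}
Let $p\in(1,+\infty)$ and $u\in\G_p$.
\begin{enumerate}[label=(\roman*)]
\item Every limit of $R^{-1/p'}u(R\,\cdot)$ as $R\to+\infty$ is a cracktip of intensity $M(u)$.
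\item If $\PP_u(x_n)\to M(u)$ along a bounded sequence $(x_n)\subset D$, then $u$ is a cracktip.
\end{enumerate}
\end{theorem}

For $p=2$ this belongs to the circle of the Koebe and Beurling distortion estimates.

\medskip
\noindent{\bf Comments about the proof.} Let $v$ be the conjugate function of $u\in\G_p$. For $p\le2$ we show that
\[
\frac{\sqrt{u(x_1)u(x_2)}\;\bigl(v(x_1)-v(x_2)\bigr)}{|x_1-x_2|}
\]
obeys a maximum principle. This ratio is constant on the mirror pairs of a cracktip, and $\PP_u$ is its value on the diagonal. Doubling the variables is the method of Ishii and Lions \cite{IL}; see \cite{An} for its use in sharp estimates. The key computation has the wrong sign for large $p$. For $p>2$ we therefore construct a change of variables which turns $u$ into an element of $\G_{p'}$ with the same positivity set. It requires a gradient bound of the type proved by Lewis, Nystr\"om and Poggi-Corradini \cite{LNP}.

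Minimality forces all cracktips that arise as blow-up limits to have the same intensity. By Theorem~\ref{liou}, a blow-up limit with a singular point is then itself a cracktip, so singular points cannot accumulate. This last step follows \cite{Bo,CLLS}, and the decay of the energy at the other points is obtained by compactness, as in \cite{BL}. At endpoints we linearize around the cracktip, adapting the strategy developed for the Mumford--Shah functional in \cite{AM,DFG}.

\section{Preliminaries}

\subsection{Notation and classical facts}

We write $\e_1,\e_2$ for the canonical basis, $\xi^\perp$ for the rotation of $\xi$ by $\pi/2$, and
\[
k=\frac1{p'},\qquad b=1+p'-\frac{2p'}q,\qquad \sigma(\xi)=|\xi|^{p-2}\xi,\qquad T(\xi)=\sigma(\xi)\otimes\xi-\frac1p|\xi|^pI .
\]
Condition \eqref{q} means $b>0$, and it implies $q>2/p$. Decreasing $q$, we assume $b<1$, and also $b\le\beta$ when $\Omega$ is of class $C^{1,\beta}$. The functions $f$ and $u_\Sigma$ are extended by zero. Closed sets converge in the sense of Kuratowski.

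Besides the basic theory of the $p$-Laplacian \cite{HKM}, we use the following facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $w\in W^{1,p}_0(B_r)$, or if $w\in W^{1,p}(B_r)$ vanishes quasi everywhere on a continuum in $\overline B_r$ of diameter at least $r/4$, then
\[
\|w\|_{L^p(B_r)}\le Cr\|\nabla w\|_{L^p(B_r)},\qquad \int_{B_r}|fw|\le Cr^{(1+b)/p'}\|\nabla w\|_{L^p(B_r)} .
\]
These are the Poincar\'e and Sobolev inequalities; see \cite[Sections 2 and 4]{BL}. Solving the Dirichlet problem in $B_r$, we get a field $\sigma_f$ with $-\dv\sigma_f=f$ in $B_r$ and $\int_{B_r}|\sigma_f|^{p'}\le Cr^{1+b}$.

\item\label{F2} Let $F\subset\overline B_1$ be closed, with every component meeting $\partial B_1$. If $w\in W^{1,p}(B_1)$ vanishes on $F$ and $-\Delta_pw=g\in L^q$ in $B_1\setminus F$, then on each compact subset of $B_1$ a H\"older norm of $w$ is at most $C(\|w\|_p+\|g\|_q^{1/(p-1)})$. The exponent and $C$ do not depend on $F$ \cite[Chapter 4]{MZ}.

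\item\label{F3} Let $u$ be a nonconstant $p$-harmonic function in a planar domain (see \cite{Ma,AL}). Its complex gradient is quasiregular, with distortion depending only on $p$, and $u$ is real analytic where $\nabla u\neq0$. From a critical point $x_0$ there issue four arcs, in cyclic order, along which $u-u(x_0)$ is alternately positive and negative. The same holds for $u-\phi$ if $\phi$ is $p$-harmonic, has the same value and the same nonzero gradient as $u$ at $x_0$, and does not coincide with $u$ near $x_0$. In a simply connected domain $u$ has a $p'$-harmonic conjugate $v$, defined by $\nabla v=\sigma(\nabla u)^\perp$.

\item\label{F4} Let $X_1,X_2$ be smooth vector fields, and let $Z\in C^2$ satisfy $\sum_jD^2Z[X_j,X_j]\ge-C|\nabla Z|$. Then the set where $Z$ attains its maximum is invariant under the flows of $X_1$ and $X_2$ \cite{Bony}.
\end{enumerate}

\subsection{Dual formulation and compactness}

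By \cite[Section 2.5]{BL},
\begin{equation}\label{dual}
C_p(\Sigma)=\min\Bigl\{\frac1{p'}\int_\Omega|\varsigma|^{p'}:\ -\dv\varsigma=f\text{ in }\mathcal D'(\Omega\setminus\Sigma)\Bigr\},
\end{equation}
and the minimum is attained at $\varsigma=\sigma(\nabla u_\Sigma)$.

\begin{lemma}\label{comp}
Let $(F_n,w_n,g_n)$ be as in \ref{F2}, with $(w_n)$ bounded in $W^{1,p}(B_1)$ and $g_n\to0$ in $L^q$. Along a subsequence, $F_n\to F$, and $w_n\to w$ locally uniformly and strongly in $W^{1,p}_{loc}(B_1)$. The limit vanishes on $F$ and is $p$-harmonic in $B_1\setminus F$.
\end{lemma}

\begin{proof}
Uniform convergence, and hence $w=0$ on $F$, follow from \ref{F2}. Testing the equation with $\chi(w_n-w)$, where $\chi\in C^\infty_0(B_1\setminus F)$, and using the strict monotonicity of $\sigma$, we get strong convergence away from $F$. Testing it with $\chi\max(-\eps,\min(w_n,\eps))$, where $\chi\in C_0^\infty(B_1)$, gives $\int_{\{|w_n|<\eps\}}\chi|\nabla w_n|^p\le C\eps$. So no energy concentrates near $F$.
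\end{proof}

\subsection{The cracktip}

We have $\z=\frac12\rho^{-p}\bigl(\nu_{2\theta}+(1-\frac2p)\e_1\bigr)$. The curves $\rho=\mathrm{const}$ are thus nested circles around the origin, with outer normal $\nu_{2\theta}$ and length element $\rho^{-p}d\theta$. In particular $\z$ maps $\{|\theta|<\pi/2\}$ diffeomorphically onto the slit plane. Since
\begin{equation}\label{dz}
\rho\,\partial_\rho\z=-p\,\z,\qquad \partial_\theta\z=\rho^{-p}(-\sin\theta\,\nu_\theta+\cos\theta\,\tau_\theta),
\end{equation}
we find $\nabla U=\rho\nu_\theta$ and $\nabla(\rho^{-1}\sin\theta)=\rho^{p-1}\tau_\theta$. Hence $U$ is $p$-harmonic in the slit plane, $\PP_U=\cos\theta$, and a cracktip of intensity $m$ has $M=m$.

The tensor $T(\nabla U)$ is continuous across the slit, so it is locally Lipschitz and divergence free in $\R^2\setminus\{0\}$. Its flux through each of the above circles is $\int_{-\pi/2}^{\pi/2}(\cos\theta\,\nu_\theta-\frac1p\nu_{2\theta})\,d\theta=\frac\pi2\e_1$. Therefore
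\begin{equation}\label{J}
\int T(\nabla U):DX=-\frac\pi2\,X(0)\cdot\e_1\qquad\text{for all }X\in C^1_0(\R^2;\R^2).
\end{equation}

\section{Ahlfors regularity and absence of loops}\label{s3}

In Sections \ref{s3}, \ref{s5} and \ref{s6}, $\Sigma$ is a minimizer with $\diam\Sigma>0$, $u=u_\Sigma$, and
\[
\omega(x,r)=\frac1r\int_{B_r(x)}|\nabla u|^p .
\]
We fix a compact set $G$, which is either contained in $\Omega$ or, if $\Omega$ is of class $C^{1,\beta}$, equal to $\overline\Omega$. All radii are smaller than a small number $r_0=r_0(G,\Omega,\Sigma)$.

For $x\in G$ there is a retraction $\pr:\overline\Omega\cup\overline B_r(x)\to\overline\Omega$ which is $(1+Cr^b)$-Lipschitz on $\overline B_r(x)$. It is the identity if the ball lies in $\Omega$. Otherwise, write $\Omega$ as an epigraph over a nearby tangent line and move points vertically onto the graph.

\begin{lemma}\label{ahl}
For $x\in\Sigma\cap G$ we have $\omega(x,r)\le C$ and $\HH(\Sigma\cap B_r(x))\le Cr$.
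\end{lemma}

\begin{proof}
As in \cite{CLLS,BL}, compare $\Sigma$ with $(\Sigma\setminus B_r(x))\cup\pr(\partial B_r(x))$. In \eqref{dual}, use the field equal to $\sigma(\nabla u)$ outside the ball and to $\sigma_f$ inside. This gives $\frac1{p'}r\omega(x,r)+\lambda\HH(\Sigma\cap B_r(x))\le Cr+Cr^{1+b}$.
\end{proof}

Unlike the corresponding estimates in \cite{CLLS,BL}, the next one involves only the potential of $\Sigma$, and not that of the competitor.

\begin{lemma}\label{defect}
Let $x\in\Sigma$, and let $\Sigma'$ be compact and connected with $\Sigma'\Delta\Sigma\subset\overline B_r(x)$. If $\Sigma'\subset\overline\Omega$, or if $x\in G$, then
\begin{equation}\label{def}
\HH(\Sigma)-\HH(\Sigma')\le Cr\bigl(\omega(x,4r)+r^b\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\Sigma'\subset\overline\Omega$, and let $w=u_{\Sigma'}$. Take $\chi\in C_0^\infty(B_{2r}(x))$ equal to $1$ near $\overline B_r(x)$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. Put
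\[
\mathcal R=\tfrac1p|\nabla w|^p-\tfrac1p|\nabla u|^p-\sigma(\nabla u)\cdot\nabla(w-u)\ \ge\ \max\bigl\{0,\ \tfrac1{2p}|\nabla w|^p-C|\nabla u|^p\bigr\}.
\]
Since $(1-\chi)(w-u)$ is a test function for the equation of $u$,
\[
C_p(\Sigma')-C_p(\Sigma)=-\int\mathcal R-\int\sigma(\nabla u)\cdot\nabla\bigl(\chi(w-u)\bigr)+\int f\chi(w-u).
\]
Both $u$ and $w$ satisfy \ref{F1} in $B_{2r}(x)$. By Young's inequality, the terms containing $w$ in the last two integrals are absorbed by $\frac1{2p}\int_{B_{2r}(x)}|\nabla w|^p$. So the right-hand side is at most $Cr(\omega(x,2r)+r^b)$, and minimality gives \eqref{def} with $2r$ in place of $4r$.

If $x\in G$, we may assume $\HH(\Sigma')\le\HH(\Sigma)$, so that $\HH(\Sigma'\cap\overline B_r(x))\le Cr$ by Lemma~\ref{ahl}. Then $\HH(\pr\Sigma')\le\HH(\Sigma')+Cr^{1+b}$, and we apply the first case to $\pr\Sigma'$ in $\overline B_{2r}(x)$.
\end{proof}

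\begin{prop}\label{loops}
$\Sigma$ contains no simple closed curve.
\end{prop}

\begin{proof}
Let $\Gamma\subset\Sigma$ be such a curve. At $\HH$-a.e.\ $x\in\Gamma$ we have $\HH(\Sigma\cap B_r(x))/r\to2$, because $\Sigma$ is rectifiable, and $\omega(x,r)\to0$, because $|\nabla u|^p\in L^1$ \cite[Section 2.4.3]{EG}. Every small circle around such a point meets $\Gamma$ at least twice. By Eilenberg's inequality there are arbitrarily small $r$ for which $\Sigma\cap\partial B_r(x)$ consists of exactly two points. These are joined by an arc of $\Gamma$ outside $B_r(x)$, so $\Sigma\setminus B_r(x)$ is connected. Then \eqref{def} gives $2r\le o(r)$, which is absurd.
\end{proof}

\section{A Liouville theorem}

In this section we prove Theorem~\ref{liou}. Problem~\ref{pb} plays no role here.

\subsection{An operator acting on pairs of points}

For $x_1\neq x_2$ in $\R^2$, put $d=|x_1-x_2|$ and $\ell_1=-\ell_2=(x_1-x_2)/d$, and define $n$ by $n^\perp=\ell_1$. Let $u_j$ be positive and $p$-harmonic near $x_j$, with $\nabla u_j(x_j)=\rho_j\nu_j$, where $\rho_j>0$ and $|\nu_j|=1$. Write
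\[
\nu_j=c_j\ell_j+s_jn,\qquad t_j=s_j\ell_j-c_jn .
\]
Then $t_1=\nu_1^\perp$, $t_2=-\nu_2^\perp$ and $\ell_j=c_j\nu_j+s_jt_j$. With $\kappa=\sqrt{p-1}$, define
\[
z_j=\frac1{\kappa s_j-ic_j}\in\mathbb C,\qquad \zeta_j=z_j(\kappa\nu_j+it_j)\in\mathbb C^2,\qquad\zeta=(\zeta_1,\zeta_2),
\]
and, for a function $Z(x_1,x_2)$,
\[
\LL Z=D^2Z[\re\zeta,\re\zeta]+D^2Z[\im\zeta,\im\zeta].
\]
Thus $\LL Z\le0$ at a local maximum. The numbers $|z_j|$ are bounded above and below in terms of $p$. One has $\zeta_j=n+\xi_j\ell_j$ with $\im\xi_j=\kappa|z_j|^2$. In particular $\zeta_1-\zeta_2=(\xi_1+\xi_2)\ell_1$, and so for every $C^2$ function $\psi$,
\begin{equation}\label{Ld}
\LL\,\psi(d)=\psi''(d)\,|\xi_1+\xi_2|^2,\qquad c\le|\xi_1+\xi_2|\le C.
\end{equation}
At $x_j$, both $u_j$ and its conjugate satisfy $(p-1)h_{\nu_j\nu_j}+h_{t_jt_j}=0$, so $\LL$ annihilates them. For $g=\sqrt{u_1(x_1)u_2(x_2)}$ and $C_j=\rho_j/(2u_j(x_j))$, the chain rule gives
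\begin{equation}\label{Lg}
\LL g=-\kappa^2g\,|C_1z_1-C_2z_2|^2 .
\end{equation}

The next lemma plays the role of the Alt--Caffarelli--Friedman estimate \cite{ACF}.

\begin{lemma}\label{acf}
Let $u_1,u_2:\overline B_2\to[0,1]$ be continuous, with $u_1u_2=0$ and $u_j$ $p$-harmonic in $B_2\cap\{u_j>0\}$. Then $\sqrt{u_1(y_1)u_2(y_2)}\le C(p)|y_1-y_2|$ for all $y_1,y_2\in B_1$.
\end{lemma}

\begin{proof}
Let $\psi(d)=d-d^2/16$, $\Theta=|x_1-y_1|^2+|x_2-y_2|^2$ and $Z=g-L\psi(d)-\Theta$. It suffices to show that $Z\le0$ for a large $L=L(p)$.

Otherwise $Z$ has a positive maximum in $B_2\times B_2$. At this point $x_1\ne x_2$ and $|\nabla\Theta|^2=4\Theta\le4g\le 4$. Moreover $gC_j\nu_j=L\psi'\ell_j+\nabla_{x_j}\Theta$, where $\frac12\le\psi'\le1$. Hence $\rho_j>0$, $gC_j=L\psi'+O(|\nabla\Theta|)$ and $z_j=i+O(|\nabla\Theta|/L)$. By \eqref{Lg}, $\LL g\ge-C|\nabla\Theta|^2/g\ge-C$. With \eqref{Ld} we get $\LL Z\ge cL-C>0$, a contradiction.
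\end{proof}

Applying the lemma in $B_{2R}$ and letting $R\to+\infty$, we obtain the following for functions $u_1,u_2$ of this kind defined on $\R^2$:
\begin{equation}\label{twophase}
\text{if }\ \sup_{B_R}u_1\,\sup_{B_R}u_2=o(R^2),\ \text{ then }u_1\equiv0\text{ or }u_2\equiv0 .
\end{equation}

\begin{lemma}\label{basic}
Let $u\in\G_p$. The sets $\{u>s\}$, $s\ge0$, are connected, and $\nabla u\neq0$ in $D$. Let $v$ be the conjugate of $u$ in $D$, and put
\[
w=v(x_1)-v(x_2),\qquad \Pi(x_1,x_2)=\sqrt{u(x_1)u(x_2)}\;w .
\]
Then, with constants depending only on $p$ and $M(u)$:
\begin{enumerate}[label=(\roman*)]
\item $|w|\le CR^{1/p}$ if $x_1,x_2$ lie in one component of $D\cap B_R(y)$ and $B_R(y)\not\subset D$;
\item $\Pi\le Cd$ on $D\times D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Connectedness follows from \eqref{twophase}, applied to the restrictions of $u-s$ to two components of $\{u>s\}$. Suppose $x_0\in D$ is critical. Joining the two positive arcs of \ref{F3} inside $\{u>u(x_0)\}$, we get a Jordan curve in $\{u\ge u(x_0)\}$ which encloses a negative arc. Since $D$ is simply connected, this contradicts the minimum principle.

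(i) Let $R<r<2R$. The ascending gradient line of $u$ from any point of $D\cap B_R(y)$ stays in $D$ and reaches $\partial B_r(y)$, and $v$ is constant on it. So every value between $v(x_1)$ and $v(x_2)$ is taken on $D\cap\partial B_r(y)$, whence $|w|\le\int_{\partial B_r(y)}|\nabla u|^{p-1}$. Since $u$ is a subsolution and $u\le CR^k$ in $B_{4R}(y)$, Caccioppoli's inequality gives $\int_{B_{2R}(y)}|\nabla u|^p\le CR$. Averaging in $r$ and using H\"older's inequality, we get (i).

(ii) If $2d\le\dist(x_1,D^c)$, use Harnack's inequality and $|\nabla v|\le M(u)/u$ on the segment $[x_1,x_2]$. Otherwise, let $R$ be the least of the numbers $2^jd$, $j\ge2$, such that $x_1,x_2$ lie in one component of $D\cap B_R(x_1)$. Then $\sqrt{u(x_1)u(x_2)}\le CdR^{k-1}$. This is clear if $R\le8d$. If $R>8d$, it follows from Lemma~\ref{acf} applied to two components of $D\cap B_{R/2}(x_1)$. Now use (i).
\end{proof}

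Note that $\G_p$ is closed under nonzero locally uniform limits of functions $u_n$ with $u_n(0)=0$ and $M(u_n)$ bounded. Indeed, a Jordan curve in the limit positivity set bounds a disc in $\{u_n>0\}$ for large $n$, and the minimum principle applies there. The convergence is $C^1_{loc}$ in the limit positivity set, which is connected, so the functions $\Pi$ converge too.

The whole argument rests on the following computation, in which $\LL$ is formed with $u_1=u_2=u$.

\begin{lemma}\label{alg}
Suppose that $\Pi>0$ at $(x_1,x_2)$ and that $|\nabla_{x_j}\Pi-\mu\ell_j|\le\eta\mu$ for $j=1,2$, with $\mu>0$ and $0\le\eta\le1$. Then
\[
\Bigl|\LL\Pi-\frac{\mu^2}{\Pi}\,(p-1)(3-p)\,|z_1z_2|^2\,(c_1s_2-c_2s_1)^2\Bigr|\le C(p)\,\frac{\mu^2}{\Pi}\,\eta .
\]
\end{lemma}

\begin{proof}
We have $\nabla_{x_j}\log\Pi=C_j\nu_j+S_jt_j$ with $S_j=\rho_j^{p-1}/w$. The hypothesis therefore says that
\begin{equation}\label{first}
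(C_j,S_j)=\frac\mu\Pi\,\bigl((c_j,s_j)+O(\eta)\bigr).
\end{equation}
Since $\LL w=0$, the product rule and \eqref{Lg} give
\[
\frac{\LL\Pi}{\Pi}=-\kappa^2|C_1z_1-C_2z_2|^2+2\kappa\re\Bigl[(C_1z_1+C_2z_2)\,\overline{i(S_1z_1+S_2z_2)}\Bigr].
\]
This is a quadratic form in $(C_j,S_j)$ with bounded coefficients, so it suffices to evaluate it at $(c_j,s_j)$. With $\Delta_\pm=c_1s_2\pm c_2s_1$,
\begin{align*}
c_1z_1-c_2z_2&=z_1z_2\,\kappa\Delta_-,\\
c_1z_1+c_2z_2&=z_1z_2(\kappa\Delta_+-2ic_1c_2),\\
i(s_1z_1+s_2z_2)&=z_1z_2(\Delta_++2i\kappa s_1s_2).
\end{align*}
Since $\Delta_+^2-4c_1c_2s_1s_2=\Delta_-^2$, the value is $|z_1z_2|^2\Delta_-^2(2\kappa^2-\kappa^4)$. Finally, $2\kappa^2-\kappa^4=(p-1)(3-p)$.
\end{proof}

\subsection{The case $1<p\le2$}

\begin{lemma}\label{rigid}
Let $p\le2$, $u\in\G_p$ and $m>0$. If $\Pi\le md$ on $D\times D$, with equality at some pair of distinct points, then $u$ is a cracktip of intensity $m$.
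\end{lemma}

\begin{proof}
Let $Z=\Pi-md$. Near a contact pair, that is, a zero of $Z$ with $d>0$, Lemma~\ref{alg} with $\mu=m$ and \eqref{Ld} give $\LL Z\ge-C|\nabla Z|$. By \ref{F4}, the contact set is invariant under the flows of $\re\zeta$ and $\im\zeta$.

At a contact pair $\nabla Z=0$ and $\LL Z\le0$. Hence $c_1s_2=c_2s_1$, and \eqref{first} becomes
\begin{equation}\label{contact}
\frac{\rho_j}{2u(x_j)}=\frac{c_j}d,\qquad\frac{\rho_j^{p-1}}{w}=\frac{s_j}d .
\end{equation}
In particular $c_j,s_j>0$. It follows that $(c_1,s_1)=(c_2,s_2)$, $\rho_1=\rho_2$ and $u(x_1)=u(x_2)$. Thus $\zeta_2$ is the mirror image of $\zeta_1$ in the bisector of $[x_1,x_2]$, and the two flows preserve this bisector. The vectors $\re\zeta_1,\im\zeta_1$ span $\R^2$. So all $x$ in some disc form a contact pair with their mirror image in a fixed line.

Take this line as first axis, with $n=\e_1$, and write $\nabla u(x)=\rho\nu_\theta$ in the disc, so that $(s_1,c_1)=(\cos\theta,\sin\theta)$. From \eqref{contact} and $uw=md$,
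\[
u(x)=m\rho^{1-p}\cos\theta,\qquad x\cdot\e_2=\frac d2=m\rho^{-p}\sin\theta\cos\theta .
\]
Put $U_m=mU(\cdot/m)$ and $y(x)=m\,\z(\rho(x),\theta(x))$. Then $U_m(y)=u(x)$, $\nabla U_m(y)=\nabla u(x)$ and $y\cdot\e_2=x\cdot\e_2$. Differentiating the first equality gives $\cos\theta\;\e_1\cdot(dy-dx)=0$. Hence $y-x$ is constant, and $u$ agrees in the disc with a cracktip $U'$ of intensity $m$.

By analyticity, $u=U'$ on a component of $D\cap\{U'>0\}$. Both functions vanish on the boundary of this component, so it equals both $D$ and $\{U'>0\}$.
\end{proof}

The supremum of $\Pi/d$ might be approached only on the diagonal or at $\partial D$. The next lemma moves almost extremal pairs away from both.

\begin{lemma}\label{push}
Let $p\le2$. There are $c_0,\eps_1>0$ with the following property. Let $u\in\G_p$, $u(0)=0$, $\Pi\le md$ and $0<\eps\le\eps_1$. Suppose that $\Pi\ge(1-\eps/2)md$ at a pair of distinct points lying in one component of $D\cap B_1$. Then there is a pair lying in one component of $D\cap B_3$ at which $d\ge c_0$ and $\Pi\ge(1-6\eps)md$.
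\end{lemma}

\begin{proof}
Let $V$ be the component of $D\cap B_3$ containing the given pair. On $V\times V$ consider
\[
Z=\Pi-md\,(1-\eps\Gamma),\qquad \Gamma=3+\sqrt d-|x_1|^2-|x_2|^2\le 6 .
\]
At the given pair $\Gamma\ge1$, so $Z>0$. Wherever $Z>0$ we have $\Gamma>0$, hence $|x_1|^2+|x_2|^2<5$, and also $\Pi\ge(1-6\eps)md$ and $Z\le6\eps md$. By Lemma~\ref{basic}(i), $w$ is bounded on $V\times V$, so $\Pi\to0$ as either point approaches $\partial D$. Therefore $Z$ attains a positive maximum in $V\times V$, at a pair with $d>0$.

There $\nabla_{x_j}\Pi=\mu\ell_j+2m\eps d\,x_j$, where $\mu=m(1-\eps\Gamma-\eps\sqrt d/2)\in[m/2,m]$. Lemma~\ref{alg} with $\eta=C\eps d$ gives $\LL\Pi\ge-Cm\eps$. By \eqref{Ld}, $\LL d=0$ and $\LL(d\,\Gamma)\ge c\,d^{-1/2}-C$. Thus $0\ge\LL Z\ge m\eps(c\,d^{-1/2}-C)$, which means $d\ge c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liou} for $p\le2$]
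We may assume $u(0)=0$. Let $m=\sup\Pi/d$, which is finite by Lemma~\ref{basic}. As $h\to0+$, the value of $\Pi/d$ at the pair $x\pm h\nabla u(x)^\perp$ tends to $\PP_u(x)$. Hence $m\ge M(u)$. Both $m$ and $M$ are invariant under $u\mapsto u_R=R^{-k}u(R\,\cdot)$.

Let $u_{R_n}\to u_\infty$ with $R_n\to+\infty$. Any two points of $D$ lie in one component of $D\cap B_{R_n}$ for large $n$. So Lemma~\ref{push} applies to $u_{R_n}$ with some $\eps_n\to0$. At the resulting pairs $\Pi\ge c$, while $w\le C$ by Lemma~\ref{basic}(i). Thus $u_{R_n}$ is bounded below at both points. In the limit we obtain a pair at which $u_\infty$ satisfies $\Pi=md>0$. By Lemma~\ref{rigid}, $u_\infty$ is a cracktip of intensity $m$. Since $m=M(u_\infty)\le M(u)\le m$, this proves (i).

For (ii), rescale so that $x_n\in B_{1/2}$. Pairs close to $x_n$ then satisfy the hypothesis of Lemma~\ref{push} for $u$ itself, with $\eps_n\to0$. The same argument gives a pair at which $u$ satisfies $\Pi=md>0$, and Lemma~\ref{rigid} concludes the proof.
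\end{proof}

\subsection{The case $p>2$}

The following bound is proved in \cite{LNP} for capacitary functions. We need it in $\G_p$, and give a different proof.

\begin{lemma}\label{grad}
For $u\in\G_p$ we have $|\nabla u|\ge c(p)\,u/\dist(\cdot,D^c)$ in $D$.
\end{lemma}

\begin{proof}
Otherwise there are $u_n\in\G_p$ with $u_n(0)=1$, $\dist(0,D_n^c)=1$ and $\nabla u_n(0)\to0$. The sets $W_n=\{\frac12<u_n<2\}$ contain a fixed disc around $0$. Their components are simply connected, by the maximum and minimum principles. Along a subsequence $W_n^c$ converges to a closed set containing a nondegenerate continuum. Let $O$ be the component of its complement containing $0$; then $\partial O$ is infinite. The complex gradients of the $u_n$ are uniformly quasiregular and have no zeros. By Hurwitz's theorem, $u_n\to1$ locally uniformly in $O$.

Choose three distinct accessible points $y_j\in\partial O$, and arcs $\gamma_j$ in $O$ from $0$ to $y_j$. Fix $r$ so small that the discs $\overline B_r(y_j)$ are disjoint and each $\gamma_j$ misses the two other discs. Stop $\gamma_j$ at a point $y_j'\in B_{\eps r}(y_j)$, with $\eps$ small. For large $n$, let $V_j$ be the component of $W_n\cap B_r(y_j)$ containing $y'_j$.

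We claim that $u_n$ takes both values $\frac12$ and $2$ on $\partial V_j\cap B_r(y_j)$. If not, one of the functions $(u_n-\frac12)1_{V_j}$ and $(2-u_n)1_{V_j}$ is continuous in $B_r(y_j)$. It is bounded by $\frac32$, it is $p$-harmonic in $V_j$, and it vanishes at a point of $B_{\eps r}(y_j)$. By \ref{F2} its value at $y_j'$ is at most $\frac14$ if $\eps$ is small. This contradicts $u_n(y'_j)\to1$.

Hence there are arcs $\Gamma_j\subset V_j$ through $y_j'$ which end on both level sets. Each of these three disjoint arcs is adjacent to each of the following three disjoint connected subsets of the sphere:
\begin{itemize}
\item $\{u_n>2\}$, which is connected by Lemma~\ref{basic};
\item $\{u_n<\frac12\}\cup\{\infty\}$, since every component of $\{u_n<\frac12\}$ is unbounded;
\item the union of the arcs $\gamma_j$, each stopped at its first contact with $\Gamma_j$.
\end{itemize}
This gives a planar graph with a $K_{3,3}$ minor, which is impossible.
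\end{proof}

Now let $p>2$, $\gamma=(p-2)/(p-1)<k$ and $u\in\G_p$. Define
\[
\Phi(x)=x-\gamma\,\frac{u\nabla u}{|\nabla u|^2}(x)\quad\text{for }x\in D,\qquad \Phi(x)=x\quad\text{for }x\notin D .
\]
Thus $\Phi(x)$ is the center of the radial $p$-harmonic function $c|\cdot-y|^\gamma$ which is tangent to $u$ at $x$.

\begin{lemma}\label{into}
$\Phi(D)\subset D$.
\end{lemma}

\begin{proof}
Suppose that $x_0\in D$ and $\Phi(x_0)\notin D$, say $\Phi(x_0)=0$. Then $u$ and some $\phi=c|x|^\gamma$ have the same value and gradient at $x_0$. They do not coincide near $x_0$, since by analyticity they would coincide in all of $D$.

We first show that every component $N$ of $\{u<\phi\}$ meets $D^c$. Suppose $N\subset D$. As $\gamma<k$, we have $u<\phi$ in a punctured disc around $0$, and this punctured disc meets $D^c$; so $0\notin\overline N$. Let $\tilde u=u$ in $N$ and $\tilde u=\phi$ elsewhere. This function is $p$-superharmonic in $\R^2\setminus\{0\}$, and $0\le\tilde u\le\phi$. By comparison in punctured discs, $R^{-\gamma}\min_{\partial B_R}\tilde u$ is nonincreasing, with a limit $c_1<c$.

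The functions $R^{-\gamma}\tilde u(R\,\cdot)$ are bounded in $W^{1,p}_{loc}(\R^2\setminus\{0\})$, hence equicontinuous since $p>2$. A limit as $R\to+\infty$ is $p$-superharmonic, lies above $c_1|x|^\gamma$, and touches this function on $\partial B_1$. It therefore equals $c_1|x|^\gamma$: for $c_1=0$ by the strong minimum principle, and for $c_1>0$ by Hopf's barrier argument, as $|x|^\gamma$ has no critical point. But $D^c$ meets every circle $\partial B_R$, so the limit takes the value $c$ on $\partial B_1$. This contradiction proves the claim.

Consider the four arcs at $x_0$ given by \ref{F3} for $u-\phi$. By the claim, the two negative ones can be continued in $\{u<\phi\}$ until they reach $D^c$. Let $s$ exceed the maximum of $u$ on these two paths. The components of $\{u>\phi\}$ containing the positive arcs are unbounded, by comparison, so both meet the connected set $\{u>s\}$. We obtain a Jordan curve through $x_0$ in $\{u>\phi\}\cup\{u>s\}\cup\{x_0\}\subset D$ which encloses one of the negative paths. It thus encloses a point of $D^c$, which is impossible.
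\end{proof}

\begin{prop}\label{transform}
$\Phi$ is a homeomorphism of $\R^2$ with $\Phi(D)=D$. The function defined by $\hat u\circ\Phi=u|\nabla u|^{p-2}$ in $D$, and $\hat u=0$ in $D^c$, belongs to $\G_{p'}$. In $D$,
\begin{equation}\label{hat}
\nabla\hat u\circ\Phi=(p-1)\,\sigma(\nabla u),\qquad
\bigl(\hat u\,|\nabla\hat u|^{p'-1}\bigr)\circ\Phi=(p-1)^{1/(p-1)}\,\PP_u .
\end{equation}
\end{prop}

\begin{proof}
In $D$ write $\nabla u=\rho\nu$, with $\nu=\nu_\theta$ and $\tau=\tau_\theta$ locally. The equations $\operatorname{curl}\nabla u=0$ and $\Delta_pu=0$ read
\[
\partial_\nu\theta=\partial_\tau\log\rho,\qquad\partial_\tau\theta=-(p-1)\partial_\nu\log\rho .
\]
We compute
\begin{equation}\label{dPhi}
\nu\cdot d\Phi=\frac{\nu\cdot dx}{p-1}+\frac{\gamma u}\rho\,d\log\rho,\qquad
\tau\cdot d\Phi=\tau\cdot dx-\frac{\gamma u}\rho\,d\theta .
\end{equation}
So in the frame $(\nu,\tau)$,
\[
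D\Phi=\begin{pmatrix}A&B\\-B&(p-1)A\end{pmatrix},\qquad
A=\frac1{p-1}+\frac{\gamma u}\rho\,\partial_\nu\log\rho,\quad B=\frac{\gamma u}\rho\,\partial_\tau\log\rho .
\]
By Lemma~\ref{grad} and interior Schauder estimates, $|\Phi(x)-x|\le C\dist(x,D^c)$ and $|D\Phi|\le C$ in $D$. Hence $\Phi$ is Lipschitz on $\R^2$, with $D\Phi=I$ a.e.\ in $D^c$. The matrix above shows that $|D\Phi|^2\le C\det D\Phi$, so $\Phi$ is quasiregular.

By Sto\"\i low's theorem \cite[Chapter 5]{AIM}, $\Phi=P\circ\chi$ with $\chi$ a quasiconformal homeomorphism of $\R^2$ and $P$ entire. Since $\Phi$ and $\chi^{-1}$ have polynomial growth, $P$ is a polynomial. By Lemma~\ref{into}, each of the infinitely many points of $D^c$ has exactly one preimage under $\Phi$. So $P$ has degree one, and $\Phi$ is a quasiconformal homeomorphism with $\Phi(D)=D$.

The first identity in \eqref{dPhi} says that $d(u\rho^{p-2})=(p-1)\rho^{p-1}\,\nu\cdot d\Phi$. Quasiconformal maps preserve $W^{1,2}_{loc}$ and obey the chain rule, so \eqref{hat} follows. Next, the form $\rho\,\tau\cdot d\Phi=\rho\,\tau\cdot dx-\gamma u\,d\theta$ is closed. Indeed, the differentials of $\rho\,\tau\cdot dx$ and of $\gamma u\,d\theta$ both have density $-(p-2)\partial_\nu\rho$. Thus $(\rho\tau)\circ\Phi^{-1}$ is a gradient. It is a constant multiple of $(|\nabla\hat u|^{p'-2}\nabla\hat u)^\perp$, so $\hat u$ is $p'$-harmonic in $D$. Finally, $u\rho^{p-2}\le Cu^{1/(p-1)}$, so $\hat u$ is continuous on $\R^2$.
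\end{proof}

\begin{proof}[Proof of Theorem~\ref{liou} for $p>2$]
The transformation $u\mapsto\hat u$ commutes with rigid motions and with the rescalings of $\G_p$ and $\G_{p'}$. By \eqref{hat} it is inverted by
\begin{equation}\label{inv}
x=y+(p-2)\frac{\hat u\nabla\hat u}{|\nabla\hat u|^2}(y),\qquad u(x)=\hat u(y)\Bigl(\frac{|\nabla\hat u(y)|}{p-1}\Bigr)^{-\gamma}\qquad(y\in D).
\end{equation}
Let $\z'$ and $U'$ be given by \eqref{crack} with $p'$ in place of $p$. For $u=U$ one finds $(p-1)\Phi(\z(\rho,\theta))=\z'(\rho^{p-1},\theta)$ and $\hat U=U'((p-1)\,\cdot)$. So $p$-cracktips correspond bijectively to $p'$-cracktips, and intensities are multiplied by the constant in \eqref{hat}.

We apply the theorem to $\hat u\in\G_{p'}$, where $p'<2$. Assertion (ii) for $u$ follows from \eqref{hat}. For (i), the rescalings of $\hat u$ converge along a subsequence to a cracktip, in $C^1_{loc}$ of its positivity set. By \eqref{inv}, the limit of the rescalings of $u$ agrees with the corresponding $p$-cracktip on this set, and hence everywhere.
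\end{proof}

\section{Decay for the potential and blow-up limits}\label{s5}

We return to the setting of Section~\ref{s3}. Given $x_n\in\Sigma\cap G$ and $r_n\to0$, put
\[
\Sigma_n=\frac{\Sigma-x_n}{r_n},\quad\Omega_n=\frac{\Omega-x_n}{r_n},\quad u_n=r_n^{-k}u(x_n+r_n\cdot),\quad f_n=r_n^{2-1/p}f(x_n+r_n\cdot).
\]
Then $\Sigma_n$ solves Problem~\ref{pb} for $(\Omega_n,f_n,\lambda)$, its potential is $u_n$, and $\|f_n\|_q\le Cr_n^{b/p'}$. Along a subsequence, $\Sigma_n\to\Sigma_\infty\ni0$, all components of $\Sigma_\infty$ are unbounded, and $\Omega_n$ tends to a set $H$ which is $\R^2$ or an open half-plane. In each fixed ball, $\Sigma_n\cup\Omega_n^c$ satisfies the hypothesis of \ref{F2} for large $n$.

By Lemmas~\ref{ahl} and \ref{comp}, we may also assume that $u_n\to u_\infty$ locally uniformly and in $W^{1,p}_{loc}$. We call $u_\infty$ a \emph{blow-up limit}. It vanishes on $\Sigma_\infty\cup H^c$ and is $p$-harmonic elsewhere. By Lemma~\ref{ahl}, \ref{F1} and \ref{F2},
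\begin{equation}\label{growth}
|u_\infty|\le C\dist(\cdot,\Sigma_\infty)^k .
\end{equation}
By a diagonal argument, limits of rescalings $R^{-k}u_\infty(R\,\cdot)$ are again blow-up limits.

\subsection{Decay under a smallness condition}

\begin{prop}\label{decay}
There are $\eps_0,r_0,C>0$ and $\alpha_0=\alpha_0(p,q)\in(0,b)$ such that, if $x\in\Sigma\cap G$, $r\le r_0$ and $\omega(x,r)\le\eps_0$, then $\omega(x,s)\le C(s/r)^{\alpha_0}$ for all $s\le r$.
\end{prop}

\begin{proof}
We show that for a suitable $a=a(p)\in(0,1)$, and for $\eps_0,r_0$ small, the hypothesis implies
\[
\omega(x,ar)\le\tfrac12\omega(x,r)+r^{b/2}.
\]
The proposition follows by iteration, once $r_0^{b/2}\le\eps_0/2$.

Suppose this fails along $(x_n,r_n)$, with $r_n\to0$ and $\omega_n=\omega(x_n,r_n)\to0$. Then $\omega_n\ge ar_n^{b/2}$, so $\omega_n^{-1/p'}f_n\to0$ in $L^q$. By Lemma~\ref{comp}, $\omega_n^{-1/p}u_n$ converges in $B_1$ to a function $w$ which vanishes on $F=\Sigma_\infty\cup H^c$ and is $p$-harmonic off $F$. Moreover $w$ is bounded in $B_{1/2}$ in terms of $p$, and
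\begin{equation}\label{low}
\int_{B_a}|\nabla w|^p\ge\frac a2 .
\end{equation}

We claim that each component $O$ of $B_{1/8}\setminus F$ is convex. If not, there is a triangle $\Delta$ with two sides in $O$ whose interior meets $F$. Since $\Delta\subset H$, its interior meets $\Sigma_\infty$. For large $n$ we have $\Delta\subset\Omega_n$, and $\Sigma_n$ meets $\partial\Delta$ only in the third side. Also, $\Sigma_n\cap\Delta$ contains a path from that side to a point at a fixed height $h>0$ above it.

Replace $\Sigma_n\cap\Delta$ by its nearest-point projection onto the third side. The new set is connected. Let $\vartheta$ be the angle between $\Sigma_n$ and that side. The length decreases by at least
\[
\int_{\Sigma_n\cap\Delta}(1-|\cos\vartheta|)\ge\frac12\int_{\Sigma_n\cap\Delta}\sin^2\vartheta\ge\frac{h^2}{2\HH(\Sigma_n\cap\Delta)}\ge c>0 .
\]
This contradicts \eqref{def}, because $\omega_n\to0$. The claim is proved.

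Since $0\in F$, each $O$ lies in a half-plane $\{y\cdot\e>0\}$. Lemma~\ref{acf}, applied to $|w|1_O$ and $\max(-y\cdot\e,0)$, gives $|w(y)|\le C(p)|y|$ in $B_{1/32}$. By Caccioppoli's inequality, $\int_{B_a}|\nabla w|^p\le C(p)a^2$. This contradicts \eqref{low} if $a$ is small.
\end{proof}

We define the singular set
\[
S=\{x\in\Sigma\cap G:\ \omega(x,r)>\eps_0\text{ for all }r\le r_0\}.
\]
If $x\in(\Sigma\cap G)\setminus S$, then $\omega(x,r)\to0$. Since $\omega(\cdot,r)$ is continuous, Proposition~\ref{decay} gives
\begin{equation}\label{unif}
\omega(y,s)\le Cs^{\alpha_0}\quad\text{for all small }s\text{ and all }y\in\Sigma\cap G\text{ near }x .
\end{equation}

\subsection{Classification of singular blow-up limits}

\begin{lemma}\label{stat}
Suppose $H=\R^2$. For $X\in C^1_0(B_R;\R^2)$ and large $n$,
\[
\Bigl|\int T(\nabla u_n):DX+\lambda\int_{\Sigma_n}\dv_\tau X\,d\HH\Bigr|\le C_R\,\|DX\|_\infty\,r_n^{b/(2p')},
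\]
where $\dv_\tau$ is the tangential divergence.
\end{lemma}

\begin{proof}
Let $\|DX\|_\infty=1$, let $Y=\mathrm{id}+sX$ with $s$ small, and set $Y_\#\varsigma=(DY\varsigma/\det DY)\circ Y^{-1}$. This operation maps fields that are divergence free off $\Sigma_n$ to fields that are divergence free off $Y(\Sigma_n)$. Put $\varsigma=\sigma(\nabla u_n)$, and let $\sigma_f$ be the field of \ref{F1} for $f_n$ in $B_R$, so that $\|\sigma_f\|_{p'}\le C_Rr_n^{b/p'}$. Then $Y_\#(\varsigma-\sigma_f)+\sigma_f$, extended by $\varsigma$ outside $B_R$, is admissible in \eqref{dual} for $Y(\Sigma_n)$. Moreover
\[
\frac1{p'}\int_{B_R}|Y_\#\varsigma|^{p'}=\frac1{p'}\int_{B_R}|\varsigma|^{p'}+s\int T(\nabla u_n):DX+O(s^2).
\]
Let $I$ be the quantity to be estimated. Minimality and Lemma~\ref{ahl} give $0\le sI+C_R(s^2+r_n^{b/p'})$. Take $s=\pm r_n^{b/(2p')}$.
\end{proof}

\begin{lemma}\label{inten}
Let $u_\infty\not\equiv0$ be a blow-up limit. Then $H=\R^2$, and one of $\pm u_\infty$ belongs to $\G_p$. If it is a cracktip, then its intensity is $2\lambda/\pi$, $\Sigma_\infty$ is its slit, and $\HH|_{\Sigma_n}\rightharpoonup\HH|_{\Sigma_\infty}$.
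\end{lemma}

\begin{proof}
By \eqref{growth}, we can apply \eqref{twophase} to $|u_\infty|$ and $\dist(\cdot,H)$, and also to the restrictions of $|u_\infty|$ to two components of $\{u_\infty\neq0\}$. Hence $H=\R^2$, and $\{u_\infty\ne0\}$ is connected. By the strong maximum principle this set is a component of $\R^2\setminus\Sigma_\infty$, so it is simply connected. This proves the first assertion.

Suppose now that, after a rigid motion, $\pm u_\infty=m^{1/p}U$. Then $\Sigma_\infty$ is the slit. Let $\mu$ be a weak limit of $\HH|_{\Sigma_n}$; it has no atoms by Lemma~\ref{ahl}. For $y\in\Sigma_\infty\setminus\{0\}$ and small $\delta$, replace $\Sigma_n\cap B_\delta(y)$ by the horizontal diameter together with two arcs of $\partial B_\delta(y)$ of length $o(1)$. As $\nabla U$ is bounded near $y$, \eqref{def} gives $\mu(B_\delta(y))\le2\delta+C(y)\delta^2$. Thus $\mu\le\HH|_{\Sigma_\infty}$.

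On the other hand, let $\tau$ be the unit tangent of $\Sigma_n$. By connectedness, $\int_{\Sigma_n\cap B_R}|\tau\cdot\e_1|\,d\HH\ge R-o(1)$. It follows that $\mu=\HH|_{\Sigma_\infty}$ and $\int_{\Sigma_n\cap B_R}(1-|\tau\cdot\e_1|)\,d\HH\to0$. Hence $\int_{\Sigma_n}\dv_\tau X\,d\HH\to X(0)\cdot\e_1$ for every $X\in C^1_0$. Lemma~\ref{stat} and \eqref{J} now give $\frac\pi2m=\lambda$.
\end{proof}

\begin{prop}\label{class}
If $x_n\in S$ for all $n$, then one of $\pm u_\infty$ is a cracktip of intensity $2\lambda/\pi$ with tip at the origin. Moreover, $S$ is a finite subset of $\Omega$.
\end{prop}

\begin{proof}
We have $\int_{B_r}|\nabla u_\infty|^p\ge\eps_0r$ for all $r>0$. By Lemma~\ref{inten} we may assume $u_\infty\in\G_p$. Theorem~\ref{liou}(i) and Lemma~\ref{inten} show that every blow-up limit belonging to $\G_p$ has $M=2\lambda/\pi$. This applies to $u_\infty$. It also applies to a limit of $r^{-k}u_\infty(r\,\cdot)$ as $r\to0+$, which is nonzero by Lemma~\ref{comp}. So there are points $y_j\to0$ with $\PP_{u_\infty}(y_j)\to M(u_\infty)$. By Theorem~\ref{liou}(ii), $u_\infty$ is a cracktip.

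The gradient of a cracktip is bounded near every point except its tip, so the tip is the origin. Since $H=\R^2$, $S$ contains no point of $\partial\Omega$. If $S$ were infinite, we could choose distinct $x_n,y_n\in S$ with $r_n=|x_n-y_n|\to0$. The resulting cracktip would have unbounded gradient near the origin and near a point of $\partial B_1$, which is impossible.
\end{proof}

\section{Proof of the $C^{1,\alpha}$ regularity}\label{s6}

\subsection{Edges and triple points}

By Proposition~\ref{loops}, $\Sigma$ is a dendrite, that is, a locally connected continuum with no simple closed curve. We recall the following from \cite[Chapter X]{Na}. A point of a dendrite is either a cut point or an endpoint. An endpoint has arbitrarily small open neighborhoods whose relative boundary is a single point. A dendrite with finitely many endpoints is a finite tree.

\begin{lemma}\label{ends}
The endpoints of $\Sigma$ in $G$ are exactly the points of $S$.
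\end{lemma}

\begin{proof}
Let $x\in G$ be an endpoint, let $V$ be a neighborhood as above, and put $r=\sup_{y\in V}|y-x|$. Both $\overline V$ and $\Sigma\setminus V$ are connected, and $\HH(V)\ge r$. By \eqref{def}, $1\le C(\omega(x,4r)+r^b)$ for arbitrarily small $r$. So $x\in S$. Conversely, if $x\in S$, then $\HH(\Sigma\cap B_r(x))/r\to1$ by Proposition~\ref{class} and Lemma~\ref{inten}. At a cut point this ratio is at least $2$ for small $r$.
\end{proof}

Fix $x\in\Sigma$, and choose $G$ to be a neighborhood of $x$ in $\overline\Omega$. This is possible if $x\in\Omega$ or if $\Omega$ is of class $C^{1,\beta}$. Take a small $r$ such that $\Sigma\cap\partial B_r(x)$ is finite. Each component of $\Sigma\cap\overline B_r(x)$ meets the circle, and its endpoints lie on the circle or in the finite set $S$. So $\Sigma\cap\overline B_r(x)$ is a finite union of finite trees.

Suppose $x\notin S$. Let $\Gamma$ be an arclength parametrization of an edge near $x$, that is, of an arc of $\Sigma$ with no branch point in its interior. Replacing $\Gamma((s,t))$ by its chord, we get from \eqref{def} and \eqref{unif}
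\begin{equation}\label{camp}
\int_s^t\Bigl|\Gamma'-\frac{\Gamma(t)-\Gamma(s)}{t-s}\Bigr|^2\le2\bigl(t-s-|\Gamma(t)-\Gamma(s)|\bigr)\le C(t-s)^{1+\alpha_0}.
\end{equation}
By Campanato's criterion, $\Gamma$ is of class $C^{1,\alpha_0/2}$ up to its ends.

If two edges met at $x$ at an angle smaller than $120^\circ$, replacing their initial pieces of length $r$ by a Steiner tripod would save a length $cr$. This is excluded by \eqref{def} and \eqref{unif}. So $x$ is of type (a) or (b). Type (b) cannot occur on $\partial\Omega$, since three directions at $120^\circ$ do not fit in a closed half-plane. It remains to study the points of $S$.

\subsection{Endpoints}

Let $0\in S$. Multiplying $f$ by a constant, we may assume $\lambda=\pi/2$. By Proposition~\ref{class}, each limit of $r^{-k}u(r\,\cdot)$ as $r\to0+$ is, up to sign, a rotation of $U$. The set of these limits is connected, so the sign is fixed, and we take it to be positive.

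Consequently there is $c>0$ such that $\omega(y,c|y|)\le\eps_0$ for all $y\in\Sigma\setminus\{0\}$ near $0$. By Proposition~\ref{decay} and the argument of \eqref{camp}, the arcs $\Sigma/r$ are bounded in $C^{1,\alpha_0/2}$ locally away from the origin. Since all their limits are half-lines, near the origin we have
\[
\Sigma\setminus\{0\}=\{-e^t\nu_{\phi(t)}:t<t_0\},\qquad\phi'\text{ bounded in }C^{0,\alpha_0/2},\qquad\lim_{t\to-\infty}\phi'(t)=0 .
\]
Let $\Psi(z)$ be the rotation of $z$ by the angle $\phi(\log|z|)$. The map $\Psi$ preserves area and sends the slit onto $\Sigma$ near $0$. Put $\tilde u_t(z)=e^{-kt}u(\Psi(e^tz))$, $\NN(\xi)=|\xi|^2(1+|\xi|)^{p-2}$ and
\[
\delta(t)^2=\int_{\{1/e<|z|<e\}}\NN(\nabla\tilde u_t-\nabla U)\,dz+\int_{t-1}^{t+1}\phi'^2 .
\]
As $t\to-\infty$, $\tilde u_t\to U$ locally uniformly and $\delta(t)\to0$.

\begin{lemma}\label{three}
There is $L>0$, independent of the endpoint, such that for all sufficiently negative $t$,
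\[
\delta(t)\le\tfrac12\sup_{|s-t|\le L}\delta(s)+e^{bt/(6p')} .
\]
\end{lemma}

\begin{proof}
Otherwise there are $t_n\to-\infty$ such that $\delta_n=\delta(t_n)>e^{bt_n/(6p')}$ and $\delta(s)\le2\delta_n$ for $|s-t_n|\le n$. The endpoint may depend on $n$. This changes nothing, since $t_n$ can be taken as negative as we wish.

Rescale by $r_n=e^{t_n}$ and rotate, so that $\Sigma_n$ is described by $\phi_n=\phi(t_n+\cdot)-\phi(t_n)$. Let $\Psi_n$ be the corresponding map, and $\tilde u_n=u_n\circ\Psi_n$. Then $\|f_n\|_q$ and the factor $r_n^{b/(2p')}$ in Lemma~\ref{stat} are $O(\delta_n^3)$. All estimates below are local in $\R^2\setminus\{0\}$.

\smallskip
\noindent\emph{Step 1. Linearization.} Along a subsequence,
\[
\phi_n/\delta_n\rightharpoonup a\ \text{ in }H^1_{loc}(\R),\qquad(\tilde u_n-U)/\delta_n\rightharpoonup h\ \text{ in }W^{1,\min(p,2)}_{loc}.
\]
The first convergence is also locally uniform, and the second is strong in $L^2_{loc}$. We have $a(0)=0$ and $h=0$ on the slit. The quantities $\int_{s-1}^{s+1}a'^2$ and $\int_{\{1/e<|z|<e\}}|\nabla(e^{-ks}h(e^s\cdot))|^2$ are bounded uniformly in $s\in\R$. Put
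\[
\mathcal X(z)=a(\log|z|)\,z^\perp,\qquad\dot u=h-\mathcal X\cdot\nabla U,\qquad\Xi_n=(\nabla u_n)\circ\Psi_n-\nabla U .
\]
Then $\int\NN(\Xi_n)\le C\delta_n^2$, and $\Xi_n/\delta_n\rightharpoonup\nabla\dot u+D^2U\mathcal X$ in $L^1_{loc}$, with derivatives taken off the slit.

For $\xi_0$ in a compact subset of $\R^2\setminus\{0\}$, the first order Taylor remainders of $\sigma$ and $T$ at $\xi_0$ with increment $\xi$ are at most $C\NN(\xi)$. Subtract the weak equations of $u_n$ and $U$, change variables by $\Psi_n$, and divide by $\delta_n$. In the limit,
\begin{equation}\label{L1}
\dv(A\nabla\dot u)=0\ \text{ in the slit plane},\qquad A=\sigma'(\nabla U).
\end{equation}

Let $X\in C_0^\infty(\R^2;\R^2)$ be constant near $0$, and orient $\Sigma_n$ towards the origin. Its tangent makes the angle $\phi_n+\arctan\phi_n'$ with $\e_1$. Hence
\[
\int_{\Sigma_n}\dv_\tau X=X(0)\cdot\e_1+\delta_n\int_{\rm slit}(a+a')\,d(X\cdot\e_2)+o(\delta_n),
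\]
where $a$ and $a'$ are evaluated at $\log|z|$. Subtract \eqref{J} from Lemma~\ref{stat} and pass to the limit as before, using that $T(\nabla U)$ is Lipschitz across the slit. With $\dot T=T'(\nabla U)[\nabla\dot u]$ we get
\begin{equation}\label{L2}
\int\dot T:DX+\frac\pi2\int_{\rm slit}(a+a')\,d(X\cdot\e_2)=0 .
\end{equation}

\smallskip
\noindent\emph{Step 2. The limit vanishes.} We use the coordinates $(t,\theta)$ given by \eqref{crack} with $t=-p\log\rho$, and write $\dot u=e^{kt}F(t,\theta)$. In the frame $(\nu_\theta,\tau_\theta)$ we have $A=\rho^{p-2}\operatorname{diag}(p-1,1)$. By \eqref{dz},
\begin{equation}\label{form}
A\nabla\varphi\cdot\nabla\psi\,dx=\rho^{p-2}\Bigl(p\,\varphi_t\psi_t+\frac1{p'}\,\varphi_\theta\psi_\theta\Bigr)dt\,d\theta .
\end{equation}
So \eqref{L1} becomes
\begin{equation}\label{F}
pp'(F_{tt}+F_t)+F_{\theta\theta}+F=0 .
\end{equation}
Since $z^\perp\cdot\nabla U=-\frac1pe^{kt}\sin\theta$, we have $F(t,\pm\frac\pi2)=\pm g(t)$, where $g(t)=\frac1pa(t-\log p)$. By the bounds of Step 1, the function $F_0=F-g\sin\theta$ is bounded in $H^1$ on strips of unit length. It vanishes for $\theta=\pm\frac\pi2$.

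For a unit vector $\e$ and the outer normal $n$ of a circle $t=\mathrm{const}$,
\begin{align*}
\dot Tn\cdot\e&=(A\nabla\dot u\cdot n)\,\partial_\e U+(\sigma(\nabla U)\cdot n)\,\partial_\e\dot u-(\sigma(\nabla U)\cdot\nabla\dot u)\,n\cdot\e\\
&=(A\nabla\dot u\cdot n)\,\rho\,\nu_\theta\cdot\e+\rho^{p-1}(\tau_\theta\cdot\e)\,\partial_{n^\perp}\dot u .
\end{align*}
By \eqref{form}, $A\nabla\dot u\cdot n\,d\HH=p\rho^{p-2}\dot u_t\,d\theta$. The flux of $\dot T$ through the circle is therefore
\[
\int_{-\pi/2}^{\pi/2}\bigl(p(F_t+kF)\nu_\theta+F_\theta\tau_\theta\bigr)d\theta=p\int_{-\pi/2}^{\pi/2}(F_t+F)\nu_\theta\,d\theta .
\]
Here we integrated by parts; the boundary terms cancel because $F(t,\frac\pi2)=-F(t,-\frac\pi2)$. Taking $X=\chi(t)\e$ in \eqref{L2} shows that this flux equals $\frac\pi2p(g+g')\e_2$ for a.e.\ $t$. Since $\int\sin\theta\,\nu_\theta\,d\theta=\frac\pi2\e_2$, the function $W(t)=\int F_0\,\nu_\theta\,d\theta$ satisfies $W'+W=0$. It is bounded on $\R$, so $W=0$.

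Thus $F_0(t,\cdot)$ is orthogonal to $\cos\theta$ and to $\sin\theta$. The first relation and the boundary condition give $\int(\partial_\theta F_0)^2\ge4\int F_0^2$. Test \eqref{F} with $\chi(t)F_0$. The terms containing $g$ vanish by the second relation. For $J(t)=\int F_0^2\,d\theta$ we obtain
\[
\frac{pp'}2(J''+J')\ge3J\quad\text{in }\mathcal D'(\R).
\]
As $J$ is bounded, comparison with $\eps\cosh(ct)$, for a small $c>0$, gives $J=0$. Then \eqref{F} reduces to $g''+g'=0$, and the bound on $a'$ forces $g$ to be constant. Since $a(0)=0$, we conclude that $a=0$ and $h=0$.

\smallskip
\noindent\emph{Step 3. Strong convergence.} We now know that $\|\phi_n\|_\infty=o(\delta_n)$ and $\|\tilde u_n-U\|_{2}=o(\delta_n)$ locally. Let $0\le\chi\in C_0^\infty(\R)$. Let $\varphi$ be a cut-off function on $\partial B_1$, equal to $1$ near $-\e_1$ and supported in an arc of length $\eta$. Apply Lemma~\ref{stat} to
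\[
X_n(x)=(\chi\phi_n)(\log|x|)\,\varphi(x/|x|)\,x^\perp .
\]
We have $\|DX_n\|_\infty\to0$ and $\|DX_n\|_2\le(C\sqrt\eta+o(1))\delta_n$. The length term is
\[
\int_{\Sigma_n}\dv_\tau X_n=\int e^t\frac{\phi_n'(\chi\phi_n)'}{\sqrt{1+\phi_n'^2}}\,dt=\int e^t\chi\,\phi_n'^2\,dt+o(\delta_n^2).
\]
By \eqref{J}, we may replace $T(\nabla u_n)$ by $T(\nabla u_n)-T(\nabla U)$ in the bulk term. After composition with $\Psi_n$, this difference is at most $C(\min(|\Xi_n|,1)+|\phi_n|+\NN(\Xi_n))$. The first two terms are $O(\delta_n)$ in $L^2$, and the third is $O(\delta_n^2)$ in $L^1$. Hence $\int e^t\chi\phi_n'^2\le(C\sqrt\eta+o(1))\delta_n^2$. As $\eta$ is arbitrary, $\int\phi_n'^2=o(\delta_n^2)$ locally.

Finally, in the slit plane $\tilde u_n$ solves $-\dv\mathcal A_n(z,\nabla\tilde u_n)=f_n\circ\Psi_n$, where $\mathcal A_n(z,\xi)=D\Psi_n^{-1}\sigma(D\Psi_n^{-T}\xi)$. We have
\begin{gather*}
|\mathcal A_n(z,\nabla U)-\sigma(\nabla U)|\le C(|\phi_n|+|\phi_n'|),\\
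c\,\NN(\xi)\le\bigl(\mathcal A_n(z,\nabla U+\xi)-\mathcal A_n(z,\nabla U)\bigr)\cdot\xi,\\
|\mathcal A_n(z,\nabla U+\xi)-\mathcal A_n(z,\nabla U)|\le C\NN(\xi)/|\xi| .
\end{gather*}
Let now $\chi$ be a cut-off function in $\R^2\setminus\{0\}$, and $m=\max(p,2)$. Test the equations of $\tilde u_n$ and $U$ with $\chi^m(\tilde u_n-U)$, which tends to zero uniformly. Young's inequality gives
\[
\int\chi^m\NN(\nabla\tilde u_n-\nabla U)\le C\int_{\operatorname{supp}\chi}\bigl(|\tilde u_n-U|^2+\phi_n^2+\phi_n'^2\bigr)+C\|f_n\|_q=o(\delta_n^2).
\]
Altogether $\delta(t_n)=o(\delta_n)$, which is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
By Lemma~\ref{three}, the function $\bar\delta(t)=\sup_{s\le t}\delta(s)$ satisfies $\bar\delta(t)\le\frac12\bar\delta(t+L)+e^{bt/(6p')}$. So $\delta(t)\le Ce^{ct}$ for some $c>0$. We interpolate between this $L^2$ bound on $\phi'$ and its bound in $C^{0,\alpha_0/2}$. For some $\alpha>0$ this gives
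\[
\|\phi'\|_{C^{0,\alpha}([t-1,t])}\le Ce^{\alpha t}.
\]
Hence $\phi$ has a limit at $-\infty$, and the tangent angle $\phi+\arctan\phi'$ is an $\alpha$-H\"older function of arclength up to the origin. This is case (c). The limit of $\phi$ determines the slit of every blow-up limit at $0$, so this blow-up limit is unique.

If $\Omega$ is of class $C^{1,\beta}$, the local description holds at every point of the compact set $\Sigma$. By Proposition~\ref{loops}, $\Sigma$ is then a finite tree.
\end{proof}

\section{Remark about the integrability of the force}

We finally show that the threshold in \eqref{q} is sharp. The functional $E_p$ is well defined for $f\in L^q$ when $q>q_0:=\max\{1,2p/(3p-2)\}$, and $q_0<q_*$.

\begin{prop}\label{sharp}
Let $\Omega=B_1$ and $q_0<q<q_*$. Let $f(x)=|x|^{-\gamma}$ with $2-1/p<\gamma<2/q$, so that $f\in L^q(\Omega)$. If $\lambda$ is small, every minimizer $\Sigma$ contains $0$ and satisfies $\dist(x,\Sigma)=o(|x|)$ as $x\to0$. In particular, $\Sigma$ is not a finite union of $C^1$ arcs near $0$.
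\end{prop}

\begin{proof}
Let $|x|=r\le\frac12$ and $s\le r/2$. Suppose that $B=B_s(x)$ does not meet $\Sigma$, and that either $\Sigma=\emptyset$ or $\dist(x,\Sigma)\le3r$. Testing the equation of $u_\Sigma$ with a bump function in $B$ gives
\[
\int_B|\nabla u_\Sigma|^p\ge c\,r^{-\gamma p'}s^{2+p'} .
\]
Add to $\Sigma$ the circle $\partial B$, a square grid of mesh $s/N$ in $B$ and, if $\Sigma\neq\emptyset$, a shortest segment from $\partial B$ to $\Sigma$. The added length is at most $CNr$. In \eqref{dual}, keep $\sigma(\nabla u_\Sigma)$ outside $B$, and use the flux of the Dirichlet solution in each cell of the grid. By Poincar\'e's inequality, the cells contribute at most $CN^{-p'}r^{-\gamma p'}s^{2+p'}$. Fixing $N$ large, we obtain from minimality
\[
(s/r)^{2+p'}\,r^{1+p'-\gamma p'}\le C\lambda ,
\]
where the exponent $1+p'-\gamma p'$ is negative.

If $0\notin\Sigma$, we may take $r=\frac12\min(1,\dist(0,\Sigma))$ and $s=r/2$. This is impossible for small $\lambda$, so $0\in\Sigma$. Taking $s=\min(\dist(x,\Sigma),r/2)$ now shows that $s/r\to0$ as $r\to0$.
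\end{proof}

\end{document}
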